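# Short time asymptotics and large deviations for Brownian motion on Sierpiński carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading term of $\log p_t(x,y)$ as $t\downarrow0$ for the heat kernel of the Brownian motion on a generalized Sierpiński carpet. On an *arbitrary* carpet it is $-t^{-1/(d_{\mathrm w}-1)}$ times an almost periodic function of $\log t$. On every planar carpet and on the Menger sponge this function is periodic, and is given by a least action principle for polygonal paths with finitely many directions. As an application we prove an analog of Schilder's theorem.

## 1. Introduction

Barlow and Bass [BB89, BB92, BB99] constructed a canonical diffusion $\{X_t\}_{t\ge0}$ on each generalized Sierpiński carpet $K$. They showed that its heat kernel satisfies, for $t\in(0,1]$,
$$
c_1t^{-d_{\mathrm f}/d_{\mathrm w}}\exp\Bigl(-c_2\Bigl(\frac{|x-y|^{d_{\mathrm w}}}{t}\Bigr)^{\frac1{d_{\mathrm w}-1}}\Bigr)\le p_t(x,y)\le c_3t^{-d_{\mathrm f}/d_{\mathrm w}}\exp\Bigl(-c_4\Bigl(\frac{|x-y|^{d_{\mathrm w}}}{t}\Bigr)^{\frac1{d_{\mathrm w}-1}}\Bigr),\tag{1.1}
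$$
where $d_{\mathrm f}$ is the Hausdorff dimension of $K$ and $d_{\mathrm w}$ is the walk dimension. Since $c_2\ne c_4$, this determines $\log p_t(x,y)$ only up to a constant factor.

For Gaussian diffusions the corresponding gap is closed by the theorems of Varadhan [Var] and Schilder [Sch]. Hino and Ramírez [HR] extended the former to general local Dirichlet forms. On carpets, however, $d_{\mathrm w}>2$ by [Kaj], so the limit of $t\log p_t(x,y)$ considered in these works vanishes. The relevant quantity is $t^{1/(d_{\mathrm w}-1)}\log p_t(x,y)$.

Its asymptotics were found by Kumagai [Kum] for a class of affine nested fractals, and Ben Arous and Kumagai [BAK] proved the analog of Schilder's theorem on the Sierpiński gasket. There the answer oscillates periodically in $\log t$. These proofs use the fact that a cell can be left through only finitely many points, which turns crossing times into a branching process. Carpets have no such structure, and to our knowledge the exponent in (1.1) has not been identified for any of them. The recent convergence of resistances [CC] and the new proof of (1.1) in [Mur] do not address it.

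The purpose of this paper is to identify this exponent. We prove the following.

- On every generalized Sierpiński carpet, $t^{1/(d_{\mathrm w}-1)}\log p_t$ is asymptotic to an almost periodic function of $\log t$ (Theorem 2.3).
- This function is periodic for points joined by an axis-parallel segment (Theorem 2.4).
- On every planar carpet and on the Menger sponge it is periodic for all pairs of points and is given by a variational formula (Theorem 2.6).

The resulting geometry is crystalline. On the standard carpet, for example, only the slopes $0,\pm\frac12,\pm1,\pm2,\infty$ occur.

In place of the branching process we use a renormalization formula (Proposition 3.5). It expresses $\log p_t$ at any deep level as a shortest path problem built from one fixed level, with an error that does not grow with the depth. Its only inputs are (1.1) and the folding invariance of the diffusion, which goes back to [BB99, BBKT]. The formula is reminiscent of heat kernel asymptotics in periodic media [Nor]. We combine it with the blow-up method of the calculus of variations [FM]. Line segments in planar carpets have been studied in [BM, DT, LLR], and we reprove the few facts about them that we need.

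Section 2 gives the framework and the main theorems, and deduces the large deviation principle. Theorems 2.3 and 2.4 are proved in Section 3, and Theorem 2.6 in Section 4.

**Notation.**

1. $|\cdot|$ and $|\cdot|_\infty$ are the Euclidean and maximum norms, and $[x,y]$ is the segment from $x$ to $y$.
2. We write $a\vee b=\max\{a,b\}$ and $a\wedge b=\min\{a,b\}$, and $\#S$ is the cardinality of $S$.
3. A real number $b$ is *$l$-adic* if $l^jb\in\mathbb Z$ for some $j\ge0$.
4. $C$ denotes a constant whose value may change from line to line.

## 2. Framework, the main theorems and an application

**Framework 2.1.** Fix integers $d\ge2$, $l\ge3$ and a non-empty proper subset $S$ of $\{0,\dots,l-1\}^d$. Put $Q_0=[0,1]^d$, $F_i(x)=(x+i)/l$ and $Q_1=\bigcup_{i\in S}F_i(Q_0)$. Let $\mathcal G_0$ be the isometry group of $Q_0$. We assume:

- (GSC1) $Q_1$ is invariant under $\mathcal G_0$.
- (GSC2) $Q_1$ is connected.
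- (GSC3) If $B$ is a box made of cubes of the grid $l^{-1}\mathbb Z^d$, with at most two cubes along each side, then the interior of $Q_1\cap B$ is empty or connected.
- (GSC4) $Q_1$ contains $[0,1]\times\{0\}^{d-1}$.

The non-empty compact set $K$ with $K=\bigcup_{i\in S}F_i(K)$ is a *generalized Sierpiński carpet*, called *planar* if $d=2$. For $w\in S^m$ put $F_w=F_{w_1}\circ\dots\circ F_{w_m}$. Let $\mu$ be the probability measure on $K$ with $\mu(F_w(K))=(\#S)^{-m}$ for all such $w$.

If $l=3$ and $S$ consists of the vectors with at most one entry equal to $1$, then $K$ is the *standard carpet* for $d=2$ and the *Menger sponge* for $d=3$.

We use the following known result; see [Kaj, Section 2 and Remark 3.13] for this formulation.

**Theorem 2.2** ([BB99, BBKT, BGK]). *Up to a constant factor there is a unique non-zero conservative regular Dirichlet form $(\mathcal E,\mathcal F)$ on $L^2(K,\mu)$ with the following properties.*

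- *$\mathcal F\cap C(K)$ and the restriction of $\mathcal E$ to it are $\mathcal G_0$-invariant.*
- *A function $u\in C(K)$ is in $\mathcal F$ if and only if $u\circ F_i\in\mathcal F$ for all $i\in S$.*
- *For some $r>0$, $\mathcal E(u,u)=r^{-1}\sum_{i\in S}\mathcal E(u\circ F_i,u\circ F_i)$ for all $u\in\mathcal F\cap C(K)$.*

*It is associated with a diffusion $(\{X_t\},\{\mathbb P_x\})$ having a continuous heat kernel $p_t(x,y)$. Set*
$$
\tau=\frac{\#S}{r},\quad d_{\mathrm w}=\log_l\tau,\quad \alpha=\log_\tau\#S,\quad \gamma=\frac1{d_{\mathrm w}-1},\quad q=1+\gamma,\quad \Phi(t,z)=\frac{|z|^q}{t^{\gamma}}.
$$
*Then there is $c_0\ge1$ such that for all $t>0$ and $x,y\in K$,*
$$
c_0^{-1}(t\wedge1)^{-\alpha}e^{-c_0\Phi(t,x-y)}\le p_t(x,y)\le c_0(t\wedge1)^{-\alpha}e^{-\Phi(t,x-y)/c_0}.\tag{2.1}
$$

We put $\kappa=l/\tau\in(0,1)$, so that $\kappa^{-\gamma}=l$. A bounded continuous function from $\mathbb R$ to a Banach space is *almost periodic* if its translates form a relatively compact set for uniform convergence.

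**Theorem 2.3.** *For every generalized Sierpiński carpet there is a unique almost periodic function $\mathbb R\ni s\mapsto\Psi_s\in C(K\times K)$ such that*
$$
\lim_{t\downarrow0}\ \sup_{x,y\in K}\bigl|t^\gamma\log p_t(x,y)+\Psi_{\log(1/t)}(x,y)\bigr|=0 .
$$

**Theorem 2.4.** *For every generalized Sierpiński carpet there is a convex function $L$ on $[0,\infty)$, with $c_0^{-1}\xi^q\le L(\xi)\le c_0\xi^q$ and $L(\xi/\kappa)=\tau L(\xi)$, such that*
$$
-\log p_t(x,y)\ge t\,L\bigl(|x-y|_\infty/t\bigr)-o(t^{-\gamma})\qquad(t\downarrow0)
$$
*uniformly in $x,y\in K$. Equality holds up to $o(t^{-\gamma})$, uniformly over all pairs such that $[x,y]$ lies in $K$ and is parallel to a coordinate axis.*

**Definition 2.5.** An absolutely continuous path $\varphi\colon[0,t]\to K$ is *polygonal* if it is affine on each member of a countable family of disjoint intervals of total length $t$.

**Theorem 2.6.** *Let $K$ be a planar generalized Sierpiński carpet or the Menger sponge. The non-degenerate segments in $K$ fall into finitely many classes, each consisting of parallel segments and closed under taking subsegments. Each class $\mathcal C$ carries a function $L_{\mathcal C}$ on the vectors parallel to it, with*
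$$
c_0^{-1}|\xi|^q\le L_{\mathcal C}(\xi)\le c_0|\xi|^q,\qquad L_{\mathcal C}(\xi/\kappa)=\tau L_{\mathcal C}(\xi),\tag{2.2}
$$
*for which the following holds. Put*
$$
A_*(t;x,y)=\inf_\varphi\int_0^tL_{\mathcal C(s)}(\dot\varphi(s))\,ds .\tag{2.3}
$$
*Here $\varphi$ runs over the polygonal paths from $x$ to $y$, $\mathcal C(s)$ is the class of the segment traversed at time $s$, and the integrand is $0$ where $\dot\varphi=0$. Then*
$$
-\log p_t(x,y)=A_*(t;x,y)+o(t^{-\gamma})\qquad(t\downarrow0)
$$
*uniformly in $x,y\in K$. Moreover $A_*(\kappa t;x,y)=lA_*(t;x,y)$, so $\Psi$ has period $\log(\tau/l)$.*

For the application and the proofs we set
$$
A_n(t;x,y)=-l^{-n}\log p_{\kappa^nt}(x,y).
$$
By Lemma 3.4 below, every subsequence of $\{A_n\}$ has a further subsequence converging locally uniformly on $(0,\infty)\times K\times K$. In the setting of Theorem 2.6 the whole sequence converges to $A_*$.

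**Corollary 2.7.** *Let $x\in K$ and $T>0$, and suppose that $A_n\to A$ along some sequence. Along that sequence the laws of $\{X_{\kappa^nt}\}_{t\in[0,T]}$ under $\mathbb P_x$ satisfy the large deviation principle on $C([0,T];K)$ with speed $l^n$ and good rate function*
$$
I(\varphi)=\sup_{0=t_0<\dots<t_k=T}\ \sum_{i=1}^kA\bigl(t_i-t_{i-1};\varphi(t_{i-1}),\varphi(t_i)\bigr)
$$
*if $\varphi(0)=x$, and $I(\varphi)=\infty$ otherwise. For planar carpets and the Menger sponge this holds as $n\to\infty$, with $A=A_*$.*

*Proof.* The law of $(X_{\kappa^nt_i})_{i=1}^k$ has density $\exp(-l^n\sum_iA_n(t_i-t_{i-1};x_{i-1},x_i))$ with respect to $\mu^{\otimes k}$, where $x_0=x$. This measure has full support and the exponents converge uniformly, so the finite-dimensional principle holds.

By the Dawson–Gärtner theorem [DZ, Theorem 4.6.1], the principle holds for pointwise convergence with rate $I$. Since $A\ge c_0^{-1}\Phi$, the rate is finite only on continuous paths.

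The strong Markov property and (2.1) give $\mathbb P_y(\sup_{s\le h}|X_s-y|>\delta)\le Ce^{-\Phi(h,\delta)/C}$. Hence the rescaled path has an increment larger than $3\delta$ over some time interval of length $h$ with probability at most $C(T/h+1)e^{-l^n\Phi(h,\delta)/C}$. As $\Phi(h,\delta)\to\infty$ when $h\downarrow0$, the laws are exponentially tight, and [DZ, Corollary 4.2.6] applies. ∎

## 3. The proofs for arbitrary carpets

**Definition 3.1.** We call the sets $K+\zeta$, $\zeta\in\mathbb Z^d$, *cells*, and put $\widetilde K=K+\mathbb Z^d$. The *folding map* is
$$
\pi(x)=(\operatorname{dist}(x_k,2\mathbb Z))_{k=1}^d .
$$
It is $1$-Lipschitz and maps each cell isometrically onto $K$, and $\widetilde K=\pi^{-1}(K)$. For each $\zeta\in\mathbb Z^d$ there is $g\in\mathcal G_0$ with $\pi(\cdot+\zeta)=g\circ\pi$.

The set $K^m=l^mK$ is a union of cells. Give each of them mass one. The corresponding heat kernel on $K^m$ and its rescaled logarithm are
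$$
p^m_t(x,y)=(\#S)^{-m}p_{\tau^{-m}t}(l^{-m}x,l^{-m}y),\qquad A^m_n(t;x,y)=-l^{-n}\log p^m_{\kappa^nt}(x,y).
$$

The kernel $p^m$ satisfies (2.1) with $t\wedge\tau^m$ in place of $t\wedge1$. Directly from the definitions,
$$
A_{n+1}(t;x,y)=l^{-1}A_n(\kappa t;x,y),\qquad A_{n+m}(t;x,y)=l^{-m}A^m_n(l^mt;l^mx,l^my)+O(l^{-n}),\tag{3.1}
$$
where the error is uniform in all the other variables.

The next lemma is the folding invariance of [BBKT], whose short proof we include.

**Lemma 3.2.** *For $y\in K^m$ and $z\in K$, we have $p_t(\pi y,z)=\sum_{E}p^m_t(y,z_E)$. Here $E$ runs over the cells of $K^m$, and $z_E$ is the point of $E$ with $\pi z_E=z$.*

*Proof.* Put $\pi_m(x)=\pi(l^mx)$ for $x\in K$. Then $g_w=\pi_m\circ F_w$ belongs to $\mathcal G_0$ for each $w\in S^m$.

Let $u$ be an eigenfunction of $\mathcal E$ with eigenvalue $\lambda$. It is continuous, so $u\circ\pi_m\in\mathcal F$ by Theorem 2.2. For $v\in\mathcal F\cap C(K)$ and $\bar v=\sum_wv\circ F_w\circ g_w^{-1}$,
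$$
\mathcal E(u\circ\pi_m,v)=r^{-m}\mathcal E(u,\bar v)=r^{-m}\lambda\int u\bar v\,d\mu=\tau^m\lambda\int(u\circ\pi_m)v\,d\mu .
$$
Thus the heat semigroup satisfies $P_t(u\circ\pi_m)=(P_{\tau^mt}u)\circ\pi_m$ for eigenfunctions, and hence for all $u\in L^2(K,\mu)$. Since the kernels are continuous, this is the claim. ∎

**Lemma 3.3.** *There are $C_1,M\ge1$ such that, with $\varepsilon_n=C_1(n+1)l^{-n}$, the following hold for all $m,n\ge0$, $s,t>l^{-n}$ and $x,y,z\in K^m$:*
$$
c_0^{-1}\Phi(t,x-y)-\varepsilon_n\le A^m_n(t;x,y)\le c_0\Phi(t,x-y)+(1+t)\varepsilon_n,\tag{3.2}
$$
$$
A^m_n(s+t+Ml^{-n};x,z)\le A^m_n(s;x,y)+A^m_n(t;y,z)+\varepsilon_n .\tag{3.3}
$$
*Moreover, for $x,z\in K$,*
$$
A_n(s+t;x,z)\ge\min_{y\in K}\{A_n(s;x,y)+A_n(t;y,z)\}.\tag{3.4}
$$

*Proof.* The bounds (3.2) follow from (2.1) and $\Phi(\kappa^nt,\cdot)=l^n\Phi(t,\cdot)$. The inequality (3.4) follows from the semigroup property and $\mu(K)=1$.

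For (3.3), put $\theta=\tau^{-n}=\kappa^nl^{-n}$ and choose $M$ with $(M+2)^\gamma\ge2^{q-1}c_0^2$. Then (2.1) gives
$$
p^m_\theta(a,y)\,p^m_\theta(y,b)\le C\theta^{-\alpha}p^m_{(M+2)\theta}(a,b).
$$
Multiply by $p^m_{\kappa^ns-\theta}(x,a)\,p^m_{\kappa^nt-\theta}(b,z)$ and integrate over $a$ and $b$. ∎

**Lemma 3.4.** *The sequence $\{A_n\}$ is bounded and equicontinuous on compact subsets of $(0,\infty)\times K\times K$. Its set $\mathcal L$ of limit points is compact and invariant under $A\mapsto l^{-j}A(\kappa^j\,\cdot\,;\cdot,\cdot)$ for $j\in\mathbb Z$. Each $A\in\mathcal L$ is symmetric in $x,y$, is $\mathcal G_0$-invariant, is non-increasing in $t$, and satisfies*
$$
c_0^{-1}\Phi(t,x-y)\le A(t;x,y)\le c_0\Phi(t,x-y),\qquad A(s+t;x,z)=\min_{y\in K}\{A(s;x,y)+A(t;y,z)\}.\tag{3.5}
$$

*Proof.* Let $t$ range over a compact subset of $(0,\infty)$, fix $N\ge1$ and put $u=t/N$. By (3.4) there are $x_0=x,\dots,x_N=y$ with
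$$
\sum_iA_n(u;x_{i-1},x_i)\le A_n(t;x,y)\le C.
$$
By (3.2), for large $n$ some step satisfies $\Phi(u,x_i-x_{i-1})\le C/N$.

Let $|t'-t|\le u/8$ and $|x'-x|\vee|y'-y|\le u$. Add steps from $x'$ to $x$ and from $y$ to $y'$, each of duration $u/4$. Change the duration of the selected step to a value in $[u/4,u]$, so that the total time, including the delays in (3.3), equals $t'$. Then (3.2) and (3.3) give
$$
A_n(t';x',y')\le A_n(t;x,y)+C/N+o(1)\qquad(n\to\infty).
$$
Each $A_n$ is continuous, so equicontinuity follows. The other assertions follow by passing to the limit in (3.1)–(3.4); monotonicity in $t$ uses $A(s;y,y)=0$. ∎

We now come to the renormalization formula. For a function $A$, a number $u>0$ and a chain $\mathbf x=(x_0,\dots,x_N)$ of points of $K^m$, put
$$
S_u[A](\mathbf x)=\sum_{i=1}^NA(u;\pi x_{i-1},\pi x_i)\vee c_0^{-1}\Phi(u,x_i-x_{i-1}).
$$
Define
$$
\mathcal R_{m,u}[A](t;x,y)=l^{-m}\min S_u[A](\mathbf x),
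$$
where the minimum is over chains from $l^mx$ to $l^my$ with $N=\lceil l^mt/u\rceil$ steps. Clearly
$$
\bigl|\mathcal R_{m,u}[A]-\mathcal R_{m,u}[A']\bigr|(t;x,y)\le(t/u+1)\sup_{K\times K}|A(u;\cdot,\cdot)-A'(u;\cdot,\cdot)|.\tag{3.6}
$$

**Proposition 3.5.** *Let $\mathcal T\subset(0,\infty)$ be compact and let $\eta>0$. For each sufficiently small $u>0$ there is $n_1$ such that*
$$
\bigl|A_{n+m}(t;x,y)-\mathcal R_{m,u}[A_n](t;x,y)\bigr|\le\eta
$$
*for all $n\ge n_1$, all $m\ge0$, all $t\in\mathcal T$ and all $x,y\in K$.*

*Proof.* Let $u\le1$, and write $\mathcal R=\mathcal R_{m,u}[A_n](t;x,y)$. Constants $C$ depend only on $K$ and $\mathcal T$. The symbol $o(1)$ refers to $n\to\infty$ with the auxiliary parameters fixed, and is uniform in $m,t,x,y$.

*Step 1: the lower bound.* Put $k=p^m_{\kappa^nu}$. By Lemma 3.2 and (3.2),
$$
-l^{-n}\log k(a,b)\ge A_n(u;\pi a,\pi b)\vee c_0^{-1}\Phi(u,a-b)-\varepsilon_n .
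$$
Fix $\theta\in(0,1)$. By the Gaussian-type tail in (3.2), both $\sup k^\theta$ and the integrals of $k(a,\cdot)^\theta$ over $K^m$ are at most $e^{o(1)l^n}$. Writing $k=k^{1-\theta}k^\theta$ in the $N$-fold convolution of $k$, we get
$$
A^m_n(Nu;l^mx,l^my)\ge(1-\theta)l^m\mathcal R-o(1)N .
$$
Now use (3.1), the boundedness in Lemma 3.4 and the arbitrariness of $\theta$. With $t_1=l^{-m}Nu\in[t,t+u]$, we obtain
$$
\mathcal R\le A_{n+m}(t_1;x,y)+o(1)\le C.\tag{3.7}
$$

Let $\mathbf x$ be a minimizing chain and put $\Delta_i=|x_i-x_{i-1}|$. Since $\Delta_i\le u+\Phi(u,\Delta_i)$, (3.7) gives $\sum_i\Delta_i\le Cl^m$.

*Step 2: lifting one step.* Fix an integer $J\ge4$, and put $\delta=2^{-2J-2}$ and $\delta_0=\delta/(2c_0^2)$. Call step $i$ *short* if $\Delta_i\le\delta_0$, and *long* otherwise.

Suppose that step $i$ is short and that $a\in K^m$ satisfies $\pi a=\pi x_{i-1}$. We claim that some $b\in K^m$ satisfies
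$$
\pi b=\pi x_i,\qquad|b-a|\le\delta,\qquad A^m_n(u;a,b)\le A_n(u;\pi x_{i-1},\pi x_i)+o(1).\tag{3.8}
$$
Indeed, Lemma 3.2 writes $p_{\kappa^nu}(\pi x_{i-1},\pi x_i)$ as a sum of terms $k(a,b)$ with $\pi b=\pi x_i$. The sum is at least $\exp(-l^n(c_0\Phi(u,\delta_0)+o(1)))$. The terms with $|b-a|>\delta$ contribute at most $\exp(-l^n(c_0^{-1}\Phi(u,\delta)-o(1)))$, which is negligible by the choice of $\delta_0$. At most $2^d$ terms remain, and (3.8) follows.

*Step 3: following the chain.* The point $b$ may be a mirror image of $x_i$ rather than $x_i$ itself. We correct this discrepancy only when it reaches a carefully chosen size.

For each of the $J$ numbers $\rho\in\{2^{-J-1},\dots,2^{-2J}\}$ put
$$
f_\rho(s)=(\operatorname{dist}(s,\mathbb Z)\vee\tfrac\rho2)\wedge\rho.
$$
The intervals $(\rho/2,\rho)$ are disjoint, so $\sum_\rho|f_\rho(s)-f_\rho(s')|\le|s-s'|$. We may therefore fix $\rho$ with
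$$
V:=\sum_{i=1}^N\sum_{j=1}^d|f_\rho(x_{i,j})-f_\rho(x_{i-1,j})|\le Cl^m/J .
$$

Starting from $y_0=x_0$, we construct points $y_i\in K^m$ with $\pi y_i=\pi x_i$ and $|y_i-x_i|_\infty<2\rho$, as follows.

- If step $i$ is short, move in time $u$ from $y_{i-1}$ to the point $b$ given by (3.8). If $|b-x_i|_\infty<2\rho$, put $y_i=b$.
- If step $i$ is short and $|b-x_i|_\infty\ge2\rho$, make a *correction*: move on from $b$ to $y_i=x_i$ in time $\rho$. The distance is at most $3\sqrt d\rho$, so by (3.2) this costs at most $C\rho+o(1)$.
- If step $i$ is long, move directly to $y_i=x_i$ in time $u+\Delta_i/J$.

A long move costs at most $C_J\Delta_i+o(1)(1+\Delta_i)$, where $C_J$ does not depend on $u$. On the other hand, $\Phi(u,\Delta_i)\ge(\delta_0/u)^\gamma\Delta_i$. So once $u$ is small in terms of $J$, the cost is at most the $i$-th term of $S_u[A_n](\mathbf x)$ plus $o(1)(1+\Delta_i)$.

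After step $N$ we make one last correction to reach $x_N$.

We next count the corrections. Two distinct real numbers with the same distance to $2\mathbb Z$, and with difference less than $1$, differ by exactly twice their distance to $\mathbb Z$.

Suppose that a correction at step $i$ is triggered by coordinate $j$. Then $\operatorname{dist}(x_{i,j},\mathbb Z)\ge\rho$. Let $i'<i$ be the last index with $y_{i',j}=x_{i',j}$. No correction or long step occurs strictly between $i'$ and $i$. A short step changes the discrepancy by at most $2\delta$, so $\operatorname{dist}(x_{i'+1,j},\mathbb Z)\le\delta\le\rho/2$.

The steps between $i'$ and $i$ thus contribute at least $\rho/2$ to $V$. These stretches are disjoint for different corrections, so there are at most $2V/\rho+1$ corrections. Their total time is at most $Cl^m/J$, and their total cost is at most $Cl^m/J+o(1)l^m$.

Concatenate all the moves by (3.3), and apply (3.1). This gives
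$$
A_{n+m}(t_2;x,y)\le\mathcal R+C/J+o(1)\quad\text{for some }t_2\in[t,\ t+u+C/J+o(1)].\tag{3.9}
$$
Choose $J$ large, then $u$ small, then $n$ large. The proposition follows from (3.7), (3.9) and the equicontinuity in Lemma 3.4. ∎

*Proof of Theorem 2.3.* For $s\ge0$ put $f(s)=-e^{-\gamma s}\log p_{e^{-s}}\in C(K\times K)$. If $e^{-s}=\kappa^nt$, then $f(s)=t^\gamma A_n(t;\cdot,\cdot)$. So $f$ is bounded and uniformly continuous by Lemma 3.4.

We use Fréchet's criterion [ABHN, Section 4.7]. It says that such an $f$ is the sum of a unique almost periodic function and a function vanishing at infinity, provided that $\{f(s+\cdot)\}_{s\ge0}$ is relatively compact for uniform convergence on $[0,\infty)$.

To check this, it suffices to consider sequences $s_k\to\infty$. Write $e^{-s_k}=\kappa^{n_k}t_k$ with $t_k\in(\kappa,1]$, and pass to a subsequence along which $t_k$ and $A_{n_k}$ converge. By Proposition 3.5 and (3.6), the functions $A_{n_k+m}$ form a Cauchy sequence in $k$, uniformly on $[\kappa^2,1]\times K\times K$ and uniformly in $m\ge0$. If $e^{-s}=\kappa^mt$ with $t\in(\kappa,1]$, then
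$$
f(s_k+s)=(tt_k)^\gamma A_{n_k+m}(tt_k;\cdot,\cdot).
$$
Hence $f(s_k+\cdot)$ converges uniformly on $[0,\infty)$. ∎

The remaining theorems rest on two lemmas. The first bounds any element of $\mathcal L$ from above in terms of *any other* element. The second gives a matching lower bound.

**Lemma 3.6.** *Let $A,B\in\mathcal L$, $t>0$ and $x,y\in K$. Suppose that for each large $m$ we are given points $z_0,\dots,z_N\in K^m$, any two consecutive ones lying in a common cell of $K^m$, and times $t_1,\dots,t_N$ bounded below by a positive constant independent of $m$. If $l^{-m}z_0\to x$, $l^{-m}z_N\to y$ and $l^{-m}\sum_it_i\to t$, then*
$$
B(t;x,y)\le\limsup_{m\to\infty}l^{-m}\sum_iA(t_i;\pi z_{i-1},\pi z_i).
$$

*Proof.* Round each $t_i$ up to a multiple of $u$. This does not increase the sum, and it adds at most $Cul^m$ to the total time. By (3.5), split the passage from $\pi z_{i-1}$ to $\pi z_i$ optimally into steps of duration $u$, and lift these steps to the common cell.

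Since $\pi$ is an isometry on that cell and $A\ge c_0^{-1}\Phi$, the resulting chain $\mathbf x$ satisfies
$$
S_u[A](\mathbf x)\le\sum_iA(t_i;\pi z_{i-1},\pi z_i).
$$
Given $\eta>0$, take $u$ and $n_1$ as in Proposition 3.5. Fix $n\ge n_1$ for which $A_n(u;\cdot,\cdot)$ is so close to $A(u;\cdot,\cdot)$ that the right side of (3.6) is at most $\eta$. Let $m\to\infty$ along a sequence with $A_{n+m}\to B$. We obtain the claim up to an error $2\eta$, with $t$ replaced by some $t'\in[t,t+Cu]$. Finally let $u$ and $\eta$ tend to $0$. ∎

**Lemma 3.7.** *Let $B\in\mathcal L$, $t>0$ and $x,y\in K$. There are an absolutely continuous path $\varphi\colon[0,t]\to K$ from $x$ to $y$ with $\dot\varphi\in L^q$, and an absolutely continuous function $g$ with $g(0)=0$ and $g(t)=B(t;x,y)$, that have the following property.*

*Let both be differentiable at $s\in(0,t)$, and put $\xi=\dot\varphi(s)$. Every sequence of integers $j\to\infty$ has a subsequence for which there are $\zeta_j\in2\mathbb Z^d$, $a\in\mathbb R^d$ and $A\in\mathcal L$ such that $l^j\varphi(s)-\zeta_j\to a$ and, for all $u<u'$:*

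1. *$[a+u\xi,a+u'\xi]\subset K^j-\zeta_j$ for all large $j$;*
2. *$(u'-u)\,\dot g(s)\ge A\bigl(u'-u;\pi(a+u\xi),\pi(a+u'\xi)\bigr)$.*

*Proof.* Repeated bisection by (3.5) defines $\varphi$ at the dyadic times of $[0,t]$, so that $g(s)=B(s;x,\varphi(s))$ satisfies
$$
g(s')-g(s)=B(s'-s;\varphi(s),\varphi(s')).
$$
The sums of $\Phi$ along all dyadic partitions are at most $c_0B(t;x,y)$. Hence $\varphi$ extends to an absolutely continuous path with $\dot\varphi\in L^q$. The displayed identity then holds for all $s<s'$, and $0\le g(s')-g(s)\le c_0\int_s^{s'}|\dot\varphi|^q$.

Choose $\zeta_j$ with $l^j\varphi(s)-\zeta_j\in[0,2]^d$, and put $B_j=l^jB(\kappa^{-j}\,\cdot\,;\cdot,\cdot)\in\mathcal L$. Pass to a subsequence along which these points converge to some $a$, $B_j$ converges to some $A$, and the set of cells of $K^j-\zeta_j$ meeting any given bounded region is eventually constant. Then
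$$
l^j\varphi(s+l^{-j}u)-\zeta_j\to a+u\xi,
$$
which gives (1).

By Lemma 3.2, $A^j_n(h;z,z')\ge A_n(h;\pi z,\pi z')$. Passing to the limit in (3.1), we get
$$
l^jB(l^{-j}h;z,z')\ge B_j(h;\pi(l^jz),\pi(l^jz')).
$$
Apply this with $h=u'-u$, $z=\varphi(s+l^{-j}u)$ and $z'=\varphi(s+l^{-j}u')$, and let $j\to\infty$. This gives (2). ∎

*Proof of Theorem 2.4.* Put $L(0)=0$ and, for $\xi>0$,
$$
L(\xi)=\xi\min\{A(1/\xi;z,z')\mid A\in\mathcal L,\ z,z'\in K,\ z_1=0,\ z'_1=1\}.
$$
The bounds on $L$ and its scaling follow from Lemma 3.4.

Let $B\in\mathcal L$, and let $[x,y]\subset K$ be parallel to the first axis. We claim that
$$
B(t;x,y)\le tL(\xi),\qquad\text{where }\xi=|x-y|/t.\tag{3.10}
$$
We may assume $\xi>0$. Choose $j$ so that each constant coordinate of the segment is in $l^{-j}\mathbb Z$ or is not $l$-adic. By subadditivity we may cut the segment and assume that it lies in one set $F_w(K)$ with $w\in S^j$.

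For $m\ge j$, the cells of $l^mF_w(K)$ along $l^m[x,y]$ then form a straight row. Let $(A,z,z')$ attain the minimum defining $L(\xi)$. On the successive interfaces of the row choose, alternately, the points that $\pi$ maps to $z$ and to $z'$. Lemma 3.6 with $t_i=1/\xi$ gives (3.10).

Next let $\xi=\lambda\xi'+(1-\lambda)\xi''>0$ with $\xi',\xi''\ge0$ and $\lambda\in(0,1)$. Traverse the edge $[0,e_1]\subset K$ at speed $\xi'$ for time $\lambda/\xi$, and at speed $\xi''$ for time $(1-\lambda)/\xi$. By (3.10),
$$
L(\xi)\le\xi B(1/\xi;0,e_1)\le\lambda L(\xi')+(1-\lambda)L(\xi'').
$$
So $L$ is convex, and hence non-decreasing.

For arbitrary $x,y$, apply Lemma 3.7 (2), taking for $u<u'$ two consecutive times at which the first coordinate of $a+u\xi$ is an integer. This gives $\dot g\ge L(|\dot\varphi_1|)$ almost everywhere. By Jensen's inequality and symmetry,
$$
B(t;x,y)\ge tL(|x-y|_\infty/t).\tag{3.11}
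$$

Thus (3.10) and (3.11) hold for every limit point of $\{A_n\}$. Finally, if $s=\kappa^nt$ with $t\in(\kappa,1]$, then $-\log p_s=l^nA_n(t;\cdot,\cdot)$ and $sL(\xi/s)=l^ntL(\xi/t)$, while $l^n$ is comparable to $s^{-\gamma}$. The theorem follows. ∎

## 4. The proof for planar carpets and the Menger sponge

Throughout this section $K$ is planar or is the Menger sponge. Note that $l\widetilde K\subset\widetilde K$.

If $\sigma\subset K$ is a non-degenerate segment, suitable lattice translates of $l^j\sigma$ accumulate on a parallel line in $\widetilde K$. If the direction is rational, then for large $j$ the segment $l^j\sigma$ covers a full period of its line modulo $\mathbb Z^d$. In that case the line through $l^j\sigma$ lies in $\widetilde K$.

The geometric input is that any segment can be shifted slightly so as to look, at *every* sufficiently deep level, like any prescribed line of its class.

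**Proposition 4.1.** *The lines in $\widetilde K$ have finitely many directions, all rational. There are finitely many disjoint classes of such lines, each consisting of parallel lines and closed under lattice translations and multiplication by $l$, with the following properties.*

1. *If $\Lambda\subset\widetilde K$ is a line, then $l^j\Lambda$ belongs to a class for all large $j$. We may thus assign to each non-degenerate segment $\sigma\subset K$ the class of the line through $l^j\sigma$ for large $j$.*
2. *If $\sigma\subset K$ has class $\mathcal C$ and $\Lambda\in\mathcal C$, then there are segments $\sigma_m\subset K$, defined for large $m$ and converging to $\sigma$, such that $l^m\sigma_m$ lies on a lattice translate of $\Lambda$.*

*Proof.* *Planar carpets.* The set $\widetilde K$ misses a $\mathbb Z^2$-periodic family of open squares of side $1/l$, so it contains no line of irrational slope.

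For a primitive $v\in\mathbb Z^2$ put $\psi(x)=v_1x_2-v_2x_1$ and $\Lambda_b=\{\psi=b\}$. The lines $\Lambda_b$ and $\Lambda_{b+1}$ are lattice translates of each other. The image of a missing square under $\psi$ is an open interval of length $(|v_1|+|v_2|)/l$. Hence only directions with $|v_1|+|v_2|\le l$ occur.

For each direction we form two classes, omitting empty ones: the lines $\Lambda_b\subset\widetilde K$ with $b\in\mathbb Z$, and those for which $b$ is not $l$-adic. Property (1) is clear. For the first class, (2) holds with $\sigma_m=\sigma$.

For the second class, let $\sigma\subset\Lambda_b$ and $\Lambda=\Lambda_{b'}$. Define $b_m$ by
$$
\lfloor l^mb_m\rfloor=\lfloor l^mb\rfloor,\qquad l^mb_m-b'\in\mathbb Z .
$$
The image under $\psi$ of an open square of the grid $l^{-m}\mathbb Z^2$ is an open interval with endpoints in $l^{-m}\mathbb Z$. So $\Lambda_b$ and $\Lambda_{b_m}$ meet exactly the same open squares of this grid.

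Project $\sigma$ orthogonally onto $\Lambda_{b_m}$, and shorten the image by $3l^{-m}$ at each end to obtain $\sigma_m$. Every open grid square met by $\sigma_m$ is then met by $\sigma\subset K$, so it belongs to some $F_w(Q_0)$ with $w\in S^m$. Also $\sigma_m\subset l^{-m}\widetilde K$, because $\Lambda\subset\widetilde K$. Hence all but finitely many points of $\sigma_m$ lie in $K$. Since $K$ is closed, $\sigma_m\subset K$.

*The Menger sponge.* We first list the lines for the standard carpet. A line $\Lambda_b$ lies in $\widetilde K$ exactly when no $3^jb$ belongs to $\psi((\frac13,\frac23)^2)+\mathbb Z$. Up to symmetry, this leaves the following cases.

- $v=(1,0)$, with $b$ in the middle-third Cantor set modulo $1$.
- $v=(1,1)$, with $b\in\frac12+\mathbb Z$.
- $v=(1,2)$, with $b\in\mathbb Z$.

The projection of the sponge onto any two coordinates is the standard carpet. So the direction of a line in $\widetilde K$ can be normalized to a vector $v\in\{0,\pm1,\pm2\}^3$ with $v_i=1$ for some $i$.

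If $v_k\ne0$, the list determines the constant $x_k-v_kx_i$ modulo $1$. If $v_k=0$, then $x_k$ lies in the Cantor set modulo $1$. Thus two parallel lines in $\widetilde K$ differ, up to a lattice translation, only in their constant coordinates. We take one class for each direction, and (1) is trivial.

If a number has two ternary expansions, the set of places of the digit $1$ in one of them is contained in that of the other. We always use the expansion with the smaller set. A point of $Q_0$ then lies in $K$ if and only if no two of its coordinates have the digit $1$ in the same place.

To obtain $\sigma_m$, change each constant coordinate of $\sigma$ as follows. Replace its digits after the $m$-th by the digits, all $0$ or $2$, of the corresponding coordinate of $\Lambda$ modulo $1$. No new digit $1$ is created, so $\sigma_m\subset K$. For large $m$, the segment $3^m\sigma_m$ lies on a lattice translate of $\Lambda$. ∎

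We can now define the functions $L_{\mathcal C}$. Let $\Lambda=a+\mathbb R\xi\subset\widetilde K$ with $\xi\ne0$. Let $\dots<u_0<u_1<\dots$ be the times at which some non-constant coordinate of $a+u\xi$ is an integer. Choose $N$ so that $(u_N-u_0)\xi$ is a primitive lattice vector. For $A\in\mathcal L$ put
$$
\operatorname{cost}_A(\Lambda,\xi)=\frac1{u_N-u_0}\sum_{i=1}^NA\bigl(u_i-u_{i-1};\pi(a+u_{i-1}\xi),\pi(a+u_i\xi)\bigr).
$$
Since $A$ is $\mathcal G_0$-invariant, this depends neither on the period chosen nor on lattice translations of $\Lambda$. Define $L_{\mathcal C}(0)=0$ and
$$
L_{\mathcal C}(\xi)=\inf\{\operatorname{cost}_A(\Lambda,\xi)\mid A\in\mathcal L,\ \Lambda\in\mathcal C\}.
$$
Each piece of $\Lambda$ between consecutive times $u_i$ lies in a single cell, so Lemma 3.4 gives (2.2).

*Proof of Theorem 2.6.* Define $A_*$ by (2.3). It is subadditive under concatenation of paths, and $A_*(\kappa t;x,y)=lA_*(t;x,y)$ by (2.2). We also have
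$$
A_*(t;x,y)\le C\Phi(t,x-y).\tag{4.1}
$$

To see this, note that the edges of all the cubes $F_w(Q_0)$ lie in $K$ by (GSC1) and (GSC4), and that those of level one form a connected set by (GSC2). Passing through nested cubes, we can therefore join any point of $F_w(K)$, $w\in S^n$, to any vertex of $F_w(Q_0)$ by countably many edges of total length at most $Cl^{-n}$. If $|x-y|_\infty<l^{-n}$, the level-$n$ cubes containing $x$ and $y$ share a vertex. So $x$ and $y$ are joined by a polygonal path of length at most $C|x-y|$. Traversing it at constant speed gives (4.1).

It remains to prove that every $B\in\mathcal L$ equals $A_*$. For then $A_n\to A_*$ locally uniformly, and writing a small time as $\kappa^nt$ with $t\in(\kappa,1]$ gives the theorem.

*Step 1: $B\le A_*$.* Let $\sigma=[x,x+t\xi]\subset K$ have class $\mathcal C$. Take any $A\in\mathcal L$ and $\Lambda\in\mathcal C$, and let $\sigma_m$ be as in Proposition 4.1 (2).

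Apply Lemma 3.6 to the successive points of $l^m\sigma_m$ at which a non-constant coordinate is an integer, with the times given by the velocity $\xi$. Consecutive points lie in a common cell of $K^m$, and the times belong to a fixed finite set. Hence $B(t;x,x+t\xi)\le t\operatorname{cost}_A(\Lambda,\xi)$. Taking the infimum over $A$ and $\Lambda$, we get
$$
B(t;x,x+t\xi)\le tL_{\mathcal C}(\xi).
$$

Now let $\varphi$ be a polygonal path of finite action, so that $\dot\varphi\in L^q$ by (2.2). Use the last inequality on finitely many of its affine pieces. On the remaining intervals use (3.5), which bounds their contribution by $c_0\int|\dot\varphi|^q$ over those intervals. This remainder can be made arbitrarily small, so $B\le A_*$.

*Step 2: $A_*\le B$.* Take $\varphi$ and $g$ from Lemma 3.7. We claim that, wherever both are differentiable,
$$
\liminf_{h\downarrow0}h^{-1}A_*(h;\varphi(s),\varphi(s+h))\le\dot g(s).\tag{4.2}
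$$
If $\xi=\dot\varphi(s)$ vanishes, this follows from (4.1).

Otherwise Lemma 3.7 gives a line $\Lambda=a+\mathbb R\xi\subset\widetilde K$. By Proposition 4.1 (1), some $l^{j_0}\Lambda$ belongs to a class $\mathcal C$. Applying Lemma 3.7 again, to the sequence $j+j_0$, we may assume that $\Lambda\in\mathcal C$. Summing Lemma 3.7 (2) over one period, we get
$$
\dot g(s)\ge\operatorname{cost}_A(\Lambda,\xi)\ge L_{\mathcal C}(\xi).
$$

Put $h=l^{-j}$. By Lemma 3.7 (1), the segment $h(\zeta_j+[a,a+\xi])$ lies in $K$ for large $j$. It has class $\mathcal C$, and its endpoints are within $o(h)$ of $\varphi(s)$ and $\varphi(s+h)$.

Fix $\eta\in(0,\frac12)$. Traverse the middle part of this segment at velocity $\xi$ for time $(1-2\eta)h$. Join its two ends to $\varphi(s)$ and $\varphi(s+h)$ by (4.1), each in time $\eta h$. This gives
$$
A_*(h;\varphi(s),\varphi(s+h))\le h\bigl(L_{\mathcal C}(\xi)+C\eta|\xi|^q+o(1)\bigr),
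$$
and (4.2) follows.

Finally put $G(0)=0$ and $G(s)=A_*(s;x,\varphi(s))$. By subadditivity and (4.1), the function $G(s)-C\int_0^s|\dot\varphi|^q$ is non-increasing. So $G$ is differentiable almost everywhere and $G(t)\le\int_0^t\dot G$. By subadditivity and (4.2), $\dot G\le\dot g$ almost everywhere. Therefore
$$
A_*(t;x,y)=G(t)\le g(t)=B(t;x,y).\qquad∎
$$

**Remark 4.2.** On the standard carpet, the list in the proof of Proposition 4.1 shows that exactly the slopes $0,\pm\frac12,\pm1,\pm2,\infty$ occur. By Theorem 2.4, the function $L$ may be used for all axis-parallel segments without changing $A_*$. By symmetry, the short time asymptotics are then determined by three functions of one variable: $L$, one for the diagonals, and one for the slopes $\pm\frac12,\pm2$.

**Remark 4.3.** Two questions are not settled here.

First, we do not prove that $\Psi$ is non-constant in $s$, although the case of the gasket [Kum, BAK] suggests that it is.

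Second, for $d\ge3$ we obtain periodicity for all pairs of points only on the Menger sponge. In the plane, the grid squares met by a line depend only on the unit interval containing its offset $b$. In higher dimensions a family of parallel lines splits into several combinatorial types, which multiplication by $l$ might permute. We do not know whether this can produce a longer period.

## References

[ABHN] W. Arendt, C. J. K. Batty, M. Hieber and F. Neubrander, *Vector-valued Laplace transforms and Cauchy problems*, 2nd ed., Birkhäuser, 2011.

[BAK] G. Ben Arous and T. Kumagai, Large deviations for Brownian motion on the Sierpinski gasket, *Stochastic Process. Appl.* 85 (2000), 225–235.

[BB89] M. T. Barlow and R. F. Bass, The construction of Brownian motion on the Sierpiński carpet, *Ann. Inst. H. Poincaré Probab. Statist.* 25 (1989), 225–257.

[BB92] M. T. Barlow and R. F. Bass, Transition densities for Brownian motion on the Sierpiński carpet, *Probab. Theory Related Fields* 91 (1992), 307–330.

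[BB99] M. T. Barlow and R. F. Bass, Brownian motion and harmonic analysis on Sierpinski carpets, *Canad. J. Math.* 51 (1999), 673–744.

[BBKT] M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev, Uniqueness of Brownian motion on Sierpiński carpets, *J. Eur. Math. Soc.* 12 (2010), 655–701.

[BGK] M. T. Barlow, A. Grigor'yan and T. Kumagai, On the equivalence of parabolic Harnack inequalities and heat kernel estimates, *J. Math. Soc. Japan* 64 (2012), 1091–1146.

[BM] C. Bandt and M. Mubarak, Distribution of distances and interior distances for certain self-similar measures, *Arab. J. Sci. Eng.* 29 (2004), 111–124.

[CC] S. Cao and Z.-Q. Chen, Convergence of resistances on generalized Sierpiński carpets, arXiv:2402.01949.

[DT] E. Durand-Cartagena and J. T. Tyson, Rectifiable curves in Sierpiński carpets, *Indiana Univ. Math. J.* 60 (2011), 285–309.

[DZ] A. Dembo and O. Zeitouni, *Large deviations techniques and applications*, 2nd ed., Springer, 1998.

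[FM] I. Fonseca and S. Müller, Quasi-convex integrands and lower semicontinuity in $L^1$, *SIAM J. Math. Anal.* 23 (1992), 1081–1098.

[HR] M. Hino and J. A. Ramírez, Small-time Gaussian behavior of symmetric diffusion semigroups, *Ann. Probab.* 31 (2003), 1254–1295.

[Kaj] N. Kajino, An elementary proof that walk dimension is greater than two for Brownian motion on Sierpiński carpets, *Bull. London Math. Soc.* 55 (2023), 508–521.

[Kum] T. Kumagai, Short time asymptotic behaviour and large deviation for Brownian motion on some affine nested fractals, *Publ. Res. Inst. Math. Sci.* 33 (1997), 223–240.

[LLR] K.-S. Lau, J. J. Luo and H. Rao, Topological structure of fractal squares, *Math. Proc. Cambridge Philos. Soc.* 155 (2013), 73–86.

[Mur] M. Murugan, Poincaré inequalities on generalized Sierpiński carpets, arXiv:2612.16067.

[Nor] J. R. Norris, Long-time behaviour of heat flow: global estimates and exact asymptotics, *Arch. Rational Mech. Anal.* 140 (1997), 161–195.

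[Sch] M. Schilder, Some asymptotic formulas for Wiener integrals, *Trans. Amer. Math. Soc.* 125 (1966), 63–85.

[Var] S. R. S. Varadhan, On the behavior of the fundamental solution of the heat equation with variable coefficients, *Comm. Pure Appl. Math.* 20 (1967), 431–455.
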